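\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbf P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Kb}{{\overline K}}
\newcommand{\et}{{\text{\'et}}}
\newcommand{\RP}{R\Gamma_{\Delta}}
\newcommand{\tors}{\mathrm{tors}}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hdg}{Hdg}
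\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Spec}{Spec}

\title[Log prisms and semistable lattices]{Logarithmic prismatic cohomology, cellular complexes, and semistable lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the logarithmic prismatic cohomology of a semistable projective scheme over a $p$-adic ring of integers is obtained by applying Kisin's functor, term by term, to a complex of Galois lattices that computes the \'etale cohomology of the generic fibre. As an application, crystalline, de Rham and Hodge cohomology are recovered from this complex with all their torsion, with no restriction on $p$, the degree or the ramification. The main tool is a prismatic version of the basic lemma of Beilinson and Nori.
We then show that \'etale cohomology modulo $p^n$ in degree $i$ is a quotient of two lattices in a semistable representation with weights in $[0,i]$. For a projective generic fibre, this representation can be taken to be the $i$th cohomology of another semistable projective scheme.
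\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K$ be a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$, and let $X$ be a proper smooth or semistable scheme over $\cO_K$. Grothendieck asked for a functor that turns the \'etale cohomology of the generic fibre of $X$ into the crystalline cohomology of the special fibre. With $p$ inverted, Fontaine's functors do this \cite{Ts}, \cite{Fa}. This paper is about the integral problem.

Two kinds of answers are available. When the degree and the ramification are small compared with $p$, the two theories can be matched, torsion included \cite{FM}, \cite{Car}. In general, Kisin \cite{Ki} attaches to each lattice $T$ in a semistable representation a module $\fM(T)$ over $\fS=W(k)[[z]]$. Bhatt, Morrow and Scholze \cite[Theorem 1.4]{BMS1} show that $\fM(H^i_\et)$ recovers $H^i_{\rm crys}$ when $X$ is smooth and crystalline cohomology is torsion-free in degrees $i$ and $i+1$. See \cite{CK} for the semistable case and \cite{CL} for another approach. Some hypothesis is needed: there is a smooth projective surface over $\Z_2$ that has torsion in its crystalline cohomology and none in its \'etale cohomology \cite[\S2.1]{BMS1}.

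Prismatic cohomology \cite{BMS2}, \cite{BS22} deals with torsion by building a complex of $\fS$-modules directly from $X$, which specializes to both theories. Its logarithmic version has been constructed site-theoretically by Koshikawa and Koshikawa--Yao \cite{Ko}, \cite{KY}. Binda, Lundemo, Merici and Park \cite{BLMP} give a construction by trace methods. They also show that prismatic cohomology is a realization of logarithmic motives, so that it can be cut into pieces along divisors by means of residue sequences.

We show here that the divisors can be chosen so that every piece has free cohomology, concentrated in one degree. Each piece is then governed by Kisin's theory, and hence so is the whole complex. We now describe the results.

\subsection{Prismatic cohomology from Galois lattices}
A \emph{semistable pair} $(X,D)$ consists of a semistable projective $\cO_K$-scheme $X$ and a horizontal boundary divisor $D$, possibly empty (Definition \ref{def:pair}). We write $\RP(X,D)$ for its log prismatic cohomology over $\fS$.

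\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Let $(X,D)$ be a semistable pair of dimension $d$, and let $U=(X\setminus D)_K$. There is a complex
\[
T^\bullet=(T^0\to T^1\to\cdots\to T^{2d})
\]
of lattices in semistable representations of $G_K$, crystalline if $X$ is smooth, such that $T^i$ has Hodge--Tate weights in $[0,\min(i,d)]$ and
\[
R\Gamma_\et(U_\Kb,\Z_p)\simeq T^\bullet,\qquad \RP(X,D)\simeq \fM(T^\bullet).
\]
Here $\fM$ is applied termwise. Moreover, there are equivalences
\begin{align*}
R\Gamma_{\rm crys}((X,D)_k/W(k))&\simeq \varphi^*\fM(T^\bullet)/z,\\
R\Gamma_{\rm dR}((X,D)/\cO_K)&\simeq \varphi^*\fM(T^\bullet)/E,\\
R\Gamma(X,\Omega^j_{(X,D)})[-j]&\simeq \Hdg^j\fM(T^\bullet),
\end{align*}
where the left-hand sides are logarithmic, $E$ is the Eisenstein polynomial, and $\Hdg^j$ is the additive functor \eqref{eq:hdg}.
\end{thm}

Each $T^i$ is a sum of relative \'etale cohomology groups of locally closed subvarieties of $U$, and the differentials are restriction and boundary maps. The model $X$ is used only to choose these subvarieties in general position modulo the maximal ideal of $\cO_K$.

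The theorem is compatible with the example of \cite{BMS1} because $\fM$ is not exact. In fact it shows that any difference between $H^i\RP(X,D)$ and the module attached to a torsion-free $H^i_\et$ is an instance of this failure of exactness. See \cite{CGM} for recent work on the latter.

The proof rests on the following statement.

\begin{thm}[Theorems \ref{thm:hodgecell} and \ref{thm:prismcell}]\label{intro:basic}
Embed a semistable pair $(X,D)$ of dimension $d$ in projective space by a sufficiently ample line bundle. Let $A$ and $B$ be hypersurfaces in general position. Then
\[
\fib\bigl(\RP(X,D+A)\to \RP(X\cap B,(D+A)\cap B)\bigr)
\]
is a finite free $\fS$-module placed in degree $d$.
\end{thm}

For \'etale or Betti cohomology, this is the basic lemma of Beilinson \cite{Be87} and Nori \cite{No}. The way we assemble the pieces into a complex is due to Nori, see \cite{HM}. The closest earlier work is that of D\'eglise and Nizio\l\ \cite{DN}, who use the basic lemma to represent \'etale cohomology with $\Q_p$-coefficients by complexes of potentially semistable representations.

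The usual proofs of the basic lemma rely on the vanishing of the cohomology of an affine variety above its dimension. For logarithmic Hodge cohomology in characteristic $p$ this fails, together with Kodaira vanishing. Serre vanishing is not an immediate substitute, since it gives one half of Theorem \ref{intro:basic} for $A$ much more ample than $B$, and the other half for $B$ much more ample than $A$. We use instead a condition on the embedding which survives both cutting by a hypersurface and adding a hypersurface to the boundary. The argument for cutting goes back to \cite{De73} and appears for the Kodaira pairs of \cite{ABM}.

\subsection{Torsion in \'etale cohomology}
A finite $G_K$-module is \emph{torsion semistable with weights in $[a,b]$} if it is a quotient of two $G_K$-stable lattices in a semistable representation with Hodge--Tate weights in $[a,b]$. Torsion crystalline modules are defined similarly. This is the usual generalization of finite flat group schemes to higher weight, and it is the standing hypothesis in \cite{Liu} and in the ramification bounds of \cite{CaL}.

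The modules that one most wants to study are the groups $H^i_\et(X_\Kb,\Z/p^n)$. As far as we know, outside the range of small degree and ramification they have not been shown to satisfy this condition with weights in $[0,i]$, unless the integral cohomology is torsion-free. The crystalline lifts of \cite{EG} concern $n=1$, and their weights are not controlled by $i$. The ramification bounds of \cite{Co} are proved by a separate method.

\begin{thm}[Corollary \ref{cor:torsion}]\label{intro:torsion}
In the situation of Theorem \ref{intro:main}, $H^i_\et(U_\Kb,\Z/p^n)$ is torsion semistable with weights in $[0,\min(i,d)]$ for all $i$ and $n$. It is torsion crystalline if $X$ is smooth. One representation serves for all $n$.
\end{thm}

When there is no boundary, the mixed representation $T^i[1/p]$ can be replaced by a pure one, and coefficients can be allowed.

\begin{thm}[Theorem \ref{thm:pure}]\label{intro:pure}
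Let $X$ be a semistable projective $\cO_K$-scheme and let $\LL$ be a $\Z_p$-local system on $X_K$. For all $i$ and $n$ there is a morphism $f\colon Y\to X$, with $Y$ semistable and projective of relative dimension $i$, such that $H^i_\et(X_\Kb,\LL/p^n)$ is a quotient of two $G_K$-stable lattices in $H^i_\et(Y_\Kb,f^*\LL)[1/p]$. If $X$ is smooth, then $Y$ can be taken smooth.
\end{thm}

This is an analogue, for cohomology of any degree, of Raynaud's theorem that a finite flat commutative group scheme over $\cO_K$ is the kernel of an isogeny of abelian schemes \cite[Th\'eor\`eme 3.1.1]{BBM}. Its proof is independent of Theorem \ref{intro:main}. It uses hypersurfaces whose degree is divisible by a large power of $p$.

\subsection{Future perspectives}
The larger problem behind this paper is to attach a canonical perfect prismatic complex to every smooth projective variety over $K$, with or without a semistable model (compare \cite{MRS} for the cohomology of the structure sheaf). We do not solve it. The lattices $T^i$ can be defined for any such variety, and they become semistable over a finite extension, so Theorem \ref{intro:main} suggests a candidate. Without a semistable model, however, we cannot prove that this candidate is independent of the choices. Our method also requires projectivity, and it says nothing about general proper formal schemes.

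\subsection*{Notation}
We fix a uniformizer $\varpi$ of $K$ with Eisenstein polynomial $E\in\fS=W(k)[[z]]$, so that $\fS/E=\cO_K$. The Frobenius $\varphi$ of $\fS$ extends that of $W(k)$ by $z\mapsto z^p$. Let $C$ be the completion of $\Kb$. We fix compatible $p$-power roots $\varpi^\flat$ of $\varpi$, let $G_\infty\subset G_K$ be their stabilizer, and map $\fS$ to $A_{\inf}\subset W(C^\flat)$ by $z\mapsto[\varpi^\flat]$.

Lattices are $G_K$-stable, and $\Z_p$-local systems are torsion-free. The representation $\Q_p(-1)$ has Hodge--Tate weight $1$. Derived categories are regarded as $\infty$-categories, and quotients of complexes by $E$ or $z$ are derived.

\section{Semistable pairs and a basic lemma for Hodge cohomology}

\subsection{Pairs and transverse hypersurfaces}

\begin{defn}\label{def:pair}
A \emph{semistable pair of dimension $d$}, or simply a pair, is $P=(X,D)$, where $X$ is a regular flat projective $\cO_K$-scheme of pure relative dimension $d$, and $D$ is a divisor flat over $\cO_K$ such that $X_k+D$ is a reduced normal crossing divisor. We allow $X$ to be empty. The pair is \emph{smooth} if $X$ is smooth over $\cO_K$. We put $U(P)=(X\setminus D)_K$. A morphism of pairs is a morphism of $\cO_K$-schemes that preserves these open subschemes.
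\end{defn}

Since $k$ is perfect, $X$ is \'etale locally along $X_k$ \'etale over
\begin{equation}\label{eq:chart}
\Spec \cO_K[t_0,\dots,t_d]/(t_0\cdots t_r-\varpi),\qquad\text{with } D=\{t_{r+1}\cdots t_s=0\}.
\end{equation}
With the log structure defined by $X_k+D$, the scheme $X$ is log smooth of Cartier type over $(\cO_K,\langle\varpi\rangle)$. We write $\Omega^j_P$ for the locally free sheaf of relative logarithmic $j$-forms.

The \emph{strata} of $P$ are the connected components of the loci in $X_k$ where $X_k+D$ has a given number of branches. They are finite in number, pairwise disjoint, locally closed and smooth over $k$.

Fix an embedding $X\subset\PP^N_{\cO_K}$. A hypersurface $H\subset \PP^N_{\cO_K}$ is \emph{transverse} to $P$ if $H\cap S$ is smooth of pure codimension one in $S$, or empty, for every stratum $S$. At a closed point of $H\cap X$ we can then choose \eqref{eq:chart} with $s<d$ and $H=\{t_d=0\}$. Hence
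\[
P\cap H=(X\cap H,\,D\cap H),\qquad P+H=(X,\,D+X\cap H)
\]
are pairs, of dimensions $d-1$ and $d$. Both map to $P$, and both are smooth if $P$ is.

\begin{lemma}\label{lem:bertini}
For every sufficiently large $e$ there is a hypersurface of degree $e$ transverse to $P$.
\end{lemma}

\begin{proof}
It suffices to find an equation over $k$ and lift it arbitrarily. For infinite $k$ this is Bertini's theorem.

For finite $k$ we apply Poonen's sieve to all the strata at once. As they are disjoint, the conditions at the closed points of degree less than a given $r$ are independent for $e\gg0$. By \cite[Lemmas 2.4 and 2.6]{Po}, applied to each stratum, the equations that fail at a point of degree at least $r$ have upper density tending to $0$ as $r\to\infty$. So the proportion of transverse equations of degree $e$ tends to $\prod_S\zeta_S(\dim S+1)^{-1}>0$.
\end{proof}

Let $H$ be transverse of degree $e$. The charts \eqref{eq:chart} give exact sequences
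\begin{gather}
0\to\Omega^j_P(-e)\to\Omega^j_P\to\Omega^j_P|_{H}\to0,\label{eq:a}\\
0\to\Omega^{j-1}_{P\cap H}(-e)\to\Omega^j_P|_{H}\to\Omega^j_{P\cap H}\to0,\label{eq:b}\\
0\to\Omega^j_P\to\Omega^j_{P+H}\to\Omega^{j-1}_{P\cap H}\to0,\label{eq:c}\\
0\to\Omega^j_{P+H}(-e)\to\Omega^j_P\to\Omega^j_{P\cap H}\to0.\label{eq:d}
\end{gather}
The second comes from the conormal sequence, and the third is the residue sequence. All terms are flat over $\cO_K$, so the sequences remain exact on $X_k$.

\subsection{Positive pairs}
From now on pairs come with a projective embedding, which $P\cap H$ and $P+H$ inherit. We write
\[
H^{i,j}(P,n)=H^i\bigl(X_k,\Omega^j_P(n)\otimes_{\cO_K}k\bigr).
\]

\begin{defn}
A pair $P$ of dimension $d$ is \emph{positive} if, for all $n\ge1$,
\[
H^{i,j}(P,-n)=0\ \text{ when } i+j<d,\qquad H^{i,j}(P,n)=0\ \text{ when } i+j>d.
\]
\end{defn}

\begin{lemma}\label{lem:serre}
Every pair becomes positive after a sufficiently high Veronese re-embedding.
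\end{lemma}

\begin{proof}
The scheme $X_k$ is Cohen--Macaulay of pure dimension $d$, and $\Omega^j_P$ is locally free and vanishes unless $0\le j\le d$. By Serre vanishing and duality, for all $n\gg0$ we have $H^{i,j}(P,n)=0$ when $i>0$, and $H^{i,j}(P,-n)=0$ when $i<d$.
\end{proof}

The point of the definition is that no further re-embedding is ever needed.

\begin{prop}\label{prop:inherit}
Let $P$ be positive of dimension $d$, and let $H$ be transverse to $P$, of any degree $e\geq1$.
\begin{enumerate}
\item The pairs $P\cap H$ and $P+H$ are positive.
\item We have $H^{i,j}(P+H,0)=0$ when $i+j>d$.
\end{enumerate}
\end{prop}

\begin{proof}
All cohomology is taken on the special fibre, and $n$ ranges over the positive integers.

Let $i+j<d-1$. Then $H^{i,j}(P,-n)$ and $H^{i+1,j}(P,-n-e)$ vanish, so $H^i(\Omega^j_P(-n)|_H)=0$ by \eqref{eq:a}. Now \eqref{eq:b} gives an injection
\[
H^{i,j}(P\cap H,-n)\hookrightarrow H^{i+1,j-1}(P\cap H,-n-e).
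\]
The target vanishes by ascending induction on $j$, starting from $j<0$.

Let $i+j>d-1$. Then $H^{i,j+1}(P,n+e)$ and $H^{i+1,j+1}(P,n)$ vanish, so $H^i(\Omega^{j+1}_P(n+e)|_H)=0$ by \eqref{eq:a}. The sequence \eqref{eq:b} for $j+1$, twisted by $n+e$, gives a surjection
\[
H^{i-1,j+1}(P\cap H,n+e)\twoheadrightarrow H^{i,j}(P\cap H,n).
\]
The source vanishes by descending induction on $j$, starting from $j>d-1$. Thus $P\cap H$ is positive.

By \eqref{eq:c} there is an exact sequence
\[
H^{i,j}(P,\pm n)\to H^{i,j}(P+H,\pm n)\to H^{i,j-1}(P\cap H,\pm n),
\]
so $P+H$ is positive as well. This proves (1).

Twisting \eqref{eq:d} by $e$, we get an exact sequence
\[
H^{i-1,j}(P\cap H,e)\to H^{i,j}(P+H,0)\to H^{i,j}(P,e).
\]
For $i+j>d$ the outer terms vanish, by the positivity of $P\cap H$ and of $P$. This proves (2).
\end{proof}

\subsection{Cells}

\begin{defn}
A \emph{cell of dimension $m$} is a couple $c=(Q,B)$, where $Q=P+A$ for a positive pair $P$ of dimension $m$ and a hypersurface $A$ transverse to $P$, and $B$ is a hypersurface transverse to $Q$. For a contravariant functor $F$ from pairs to a derived category, we put
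\[
F(c)=\fib\bigl(F(Q)\to F(Q\cap B)\bigr).
\]
We also put $\Omega^j_c=\ker(\Omega^j_Q\to\Omega^j_{Q\cap B})$.
\end{defn}

\begin{thm}\label{thm:hodgecell}
Let $c$ be a cell of dimension $m$ with underlying scheme $X$. Then $R\Gamma(X,\Omega^j_c)$ is a finite free $\cO_K$-module placed in degree $m-j$.
\end{thm}

\begin{proof}
The sheaf $\Omega^j_c$ is flat over $\cO_K$ and $R\Gamma(X,\Omega^j_c)$ is perfect. So it suffices to show that $H^i(X_k,\Omega^j_c\otimes k)=0$ for $i+j\neq m$.

Let $e$ be the degree of $B$. By \eqref{eq:d}, this group is $H^{i,j}(Q+B,-e)$. The pair $Q+B$ is positive by Proposition \ref{prop:inherit}(1), which settles the case $i+j<m$.

For $i+j>m$, use the exact sequence
\[
H^{i-1,j}(Q\cap B,0)\to H^i(X_k,\Omega^j_c\otimes k)\to H^{i,j}(Q,0).
\]
We have $Q=P+A$ and $Q\cap B=(P\cap B)+A$. The local charts show that $B$ is transverse to $P$ and that $A$ is transverse to $P\cap B$. The pairs $P$ and $P\cap B$ are positive, of dimensions $m$ and $m-1$. So both outer terms vanish by Proposition \ref{prop:inherit}(2).
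\end{proof}

\section{Prismatic and \'etale realizations of cells}

\subsection{Breuil--Kisin modules}
A \emph{Breuil--Kisin module} is a finite free $\fS$-module $\fM$ with a linear map $\varphi\colon\varphi^*\fM\to\fM$ whose cokernel is killed by a power of $E$. The associated semilinear endomorphism of $\fM\otimes_\fS W(C^\flat)$ is bijective. Since $C^\flat$ is algebraically closed, $\varphi-1$ is surjective on this module. Its kernel $T(\fM)$ is a free $\Z_p$-module of the same rank as $\fM$, with an action of $G_\infty$.

Kisin \cite[Proposition 2.1.12]{Ki} proves that the functor $T$ is fully faithful. He also proves that its essential image contains $T|_{G_\infty}$ for every lattice $T$ in a semistable representation with non-negative weights \cite[\S2.1]{Ki}. \emph{Kisin's functor}, in its covariant normalization, sends such a lattice to the Breuil--Kisin module $\fM(T)$ with $T(\fM(T))=T|_{G_\infty}$.

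For $j\geq0$, let $N^j\fM=\{x\in\varphi^*\fM:\varphi(x)\in E^j\fM\}$, and let $\Fil_j\fM\subset\fM/E$ be the image of $N^j\fM$ under $E^{-j}\varphi$. This is an increasing filtration. With $\Fil_{-1}\fM=0$, we define
\begin{equation}\label{eq:hdg}
\Hdg^j\fM=\Fil_j\fM/\Fil_{j-1}\fM.
\end{equation}

\subsection{Recollections on log prismatic cohomology}
Let $P=(X,D)$ be a pair of dimension $d$. We write $\RP(P)$ for the log prismatic cohomology of its $p$-adic completion, relative to the prism $(\fS,E)$ with log structure $\mathbb N\to\fS$, $1\mapsto z$ \cite[Example 1.6]{Ko}. It is derived $(p,E)$-complete and carries a Frobenius. We use the following facts, all functorial in $P$.

\begin{itemize}
\item[(P1)] \emph{Hodge--Tate comparison} (\cite[\S5]{Ko} and formal GAGA). The complex $\RP(P)/E$ has an increasing filtration $\Fil_j(P)$, which is zero for $j<0$ and is the whole complex for $j\ge d$. Its graded pieces are $\gr_j(P)\simeq R\Gamma(X,\Omega^j_P)[-j]$. We trivialize the twists by means of $E$.

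\item[(P2)] \emph{Nygaard filtration.} There is a tower $\cdots\to N^1(P)\to N^0(P)=\varphi^*\RP(P)$ with maps $\varphi_j\colon N^j(P)\to\RP(P)$, such that $\varphi_0$ is the Frobenius and $\varphi_j|_{N^{j+1}}=E\varphi_{j+1}$. The map $\varphi_j$ induces an equivalence $N^j(P)/N^{j+1}(P)\simeq\Fil_j(P)$, and it is itself an equivalence for $j\geq d$. This is the filtration on the d\'ecalage functor $L\eta_E$ from \cite[Proposition 5.8]{BMS2}, transported along the equivalence of sheaves $\varphi^*\Delta\simeq L\eta_E\Delta$ of \cite[\S5]{KY}.

\item[(P3)] \emph{Crystalline and de Rham comparison} (\cite[\S6]{Ko}, \cite{KY}). The complex $\varphi^*\RP(P)/z$ is the log crystalline cohomology of the special fibre over $W(k)$, with log structure $1\mapsto0$. The complex $\varphi^*\RP(P)/E$ is the log de Rham cohomology of $P$.

\item[(P4)] \emph{\'Etale comparison.} There is a $G_\infty$-equivariant equivalence
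\[
R\Gamma_\et(P):=R\Gamma_\et(U(P)_\Kb,\Z_p)\simeq\fib\bigl(\varphi-1\mid\RP(P)\otimes^L_\fS W(C^\flat)\bigr).
\]
This is the comparison with Kummer \'etale cohomology of \cite[\S\S6--8]{KY}, applied after base change to $A_{\inf}$. The Kummer \'etale cohomology of $(X_C,D_C)$ is the \'etale cohomology of the complement of $D_C$ by \cite{DLLZ}.
\end{itemize}

If $P$ is smooth, we may instead give $X$ the log structure defined by $D$ alone and work over any bounded prism $(R,I)$ with a map $\cO_K\to R/I$, equipped with the trivial log structure. The same references show that the resulting cohomology commutes with completed base change in $R$, satisfies the Hodge--Tate comparison, and has a Frobenius that is an equivalence after inverting $I$. For $R=A_{\inf}$ it satisfies the \'etale comparison, equivariantly for $G_K$.

\subsection{The prismatic basic lemma}

\begin{thm}\label{thm:prismcell}
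Let $c$ be a cell of dimension $m$.
\begin{enumerate}
\item We have $\RP(c)\simeq\fM_c[-m]$ for a Breuil--Kisin module $\fM_c$.
\item The map $\Fil_j(c)\to\RP(c)/E$ identifies $\Fil_j(c)$ with $(\Fil_j\fM_c)[-m]$.
\item We have $R\Gamma_\et(c)\simeq T_c[-m]$ for a finite free $\Z_p$-module $T_c$, and $T_c|_{G_\infty}\cong T(\fM_c)$.
\end{enumerate}
\end{thm}

\begin{proof}
By (P1) and Theorem \ref{thm:hodgecell}, each $\gr_j(c)$ is a finite free $\cO_K$-module in degree $m$. Hence the same is true of $\Fil_j(c)$ and of $\RP(c)/E$, and $H^m\Fil_j(c)$ injects into $H^m(\RP(c)/E)$.

For $a\neq m$, the module $H^a(\RP(c))/E$ injects into $H^a(\RP(c)/E)=0$. Since $H^a(\RP(c))$ is derived $E$-complete, it vanishes. So a basis of $H^m(\RP(c)/E)$ lifts to a map $\fS^{\oplus r}[-m]\to\RP(c)$. This map is an equivalence modulo $E$, hence an equivalence. By (P2), the Frobenius becomes an equivalence after inverting $E$. This proves (1), and (3) follows from (P4).

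For $j\geq m$ we have $N^j(c)\simeq\RP(c)$. By descending induction, using the fibre sequences $N^{j+1}(c)\to N^j(c)\to\Fil_j(c)$, every $N^j(c)$ is concentrated in degree $m$. Put $N^j=H^mN^j(c)$. We obtain exact sequences
\[
0\to N^{j+1}\to N^j\xrightarrow{\ E^{-j}\varphi\ }\fM_c/E,
\]
in which the last map has image $H^m\Fil_j(c)$. Since $N^0=\varphi^*\fM_c$, induction on $j$ gives $N^j=N^j\fM_c$. This proves (2).
\end{proof}

\subsection{Semistability}

\begin{prop}\label{prop:sst}
Let $c=(Q,B)$ be a cell of dimension $m$. Then $V=T_c[1/p]$ is semistable with weights in $[0,m]$. It is crystalline if $Q$ is smooth. In particular, $\fM_c=\fM(T_c)$.
\end{prop}

\begin{proof}
Put $U=U(Q)$ and $Z=U(Q\cap B)$. Then $U$ is affine, $Z$ is closed in $U$, and $V=H^m_\et(U_\Kb,Z_\Kb;\Q_p)$. There is an exact sequence
\begin{equation}\label{eq:les}
H^{m-1}_\et(Z_\Kb,\Q_p)\to V\to H^m_\et(U_\Kb,\Q_p).
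\end{equation}
By the semistable comparison theorem for pairs \cite{Fa}, \cite{Be13}, the outer terms are semistable. Their weights are jumps of the Hodge filtration, so they lie in $[0,m]$.

Let $U'$ be the affine variety obtained by gluing two copies of $U$ along $Z$. It retracts onto the first copy, and its cohomology relative to that copy is the cohomology of $(U,Z)$. So $V$ is a direct summand of $H^m_\et(U'_\Kb,\Q_p)$. The cohomology of any variety over $K$ is potentially semistable \cite[\S3.3]{Be13}, hence so is $V$.

The functor $D_{\rm pst}$ is exact on potentially semistable representations. By \eqref{eq:les}, inertia therefore acts unipotently on $D_{\rm pst}(V)$. It also acts through a finite quotient, so it acts trivially. Thus $V$ is semistable, with weights in $[0,m]$.

Now suppose that $Q$ is smooth. For a bounded prism $(R,I)$ over $\cO_K$, let $\cE(R)[-m]$ be the cohomology of the cell $c$ relative to $R$, formed with the horizontal log structures. By the Hodge--Tate comparison and Theorem \ref{thm:hodgecell}, $\cE(R)\otimes^L_RR/I$ is a finite projective $R/I$-module in degree $0$. By completeness, $\cE(R)$ is a finite projective $R$-module. Its formation commutes with base change, and its Frobenius is an isomorphism after inverting $I$. So $\cE$ is a prismatic $F$-crystal in vector bundles on $\operatorname{Spf}\cO_K$, and its \'etale realization is the $G_K$-module $T_c$. The \'etale realization of such an $F$-crystal is a crystalline lattice by \cite[Theorem 5.6]{BS23}.
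\end{proof}

\section{The cellular complex and comparison theorems}

\subsection{Cell structures}

\begin{constr}\label{constr}
Let $P=(X,D)$ be a pair of dimension $d$. By Lemma \ref{lem:serre} we may assume that it is positive. Using Lemma \ref{lem:bertini}, choose hypersurfaces $A_0,\dots,A_d,B_0,\dots,B_d$, each transverse to the pair obtained from $P$ by adding the preceding ones to the boundary.

Together with $X_k+D$, these hypersurfaces cut out a normal crossing divisor on $X$, which has dimension $d+1$. So any $d+1$ of them have no common point on $X_k$, and by properness none on $X$.

For $-1\le m\le d$ and $I\subset\{0,\dots,d\}$, put
\[
P_{m,I}=(P\cap B_{m+1}\cap\dots\cap B_d)+\sum_{a\in I}A_a.
\]
Thus $P_{d,\emptyset}=P$ and $P_{-1,I}$ is empty. There are compatible maps $P_{m',I'}\to P_{m,I}$ for $m'\le m$ and $I'\supset I$. All these pairs are positive by Proposition \ref{prop:inherit}. So for $m\ge0$ and $I\neq\emptyset$, the couple
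\[
c_{m,I}=(P_{m,I},B_m)
\]
is a cell of dimension $m$.
\end{constr}

Let $\Lambda$ be a ring, and let $F$ be a contravariant functor from the diagram $(P_{m,I})$ to $\cD(\Lambda)$ that vanishes on the empty pairs. We call $F$ \emph{cellular} if
\begin{itemize}
\item[(i)] $F(c_{m,I})$ is concentrated in degree $m$, for all $m\geq0$ and $I\neq\emptyset$;
\item[(ii)] the map $F(P)\to\lim_{I\neq\emptyset}F(P_{d,I})$ is an equivalence.
\end{itemize}
The modules $H^mF(c_{m,I})$ then form a double complex. One differential is the boundary map of the triple $(P_{m+1,I},P_{m,I},P_{m-1,I})$, and the other is the alternating \v Cech differential in $I$. We denote the total complex by $C^\bullet(F)$, so that
\[
C^i(F)=\bigoplus_{m+|I|-1=i}H^mF(c_{m,I}).
\]

\begin{lemma}\label{lem:cellular}
For cellular $F$ there is an equivalence $F(P)\simeq C^\bullet(F)$, natural in $F$.
\end{lemma}

\begin{proof}
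For $I\ne\emptyset$, filter $F(P_{d,I})$ by
\[
G^m_I=\fib\bigl(F(P_{d,I})\to F(P_{m-1,I})\bigr),\qquad 0\le m\le d+1.
\]
The $m$th graded piece is $F(c_{m,I})$, which lies in degree $m$ by (i).

Finitely filtered objects with this property lie in the heart of the Beilinson $t$-structure. They form an ordinary category, equivalent to that of bounded complexes of $\Lambda$-modules, a complex being given its stupid filtration (\cite[3.1.8]{BBD}, \cite[Theorem 5.4]{BMS2}). Hence the diagram $I\mapsto F(P_{d,I})$ is naturally equivalent to the strict diagram of complexes $I\mapsto (H^mF(c_{m,I}))_m$. The homotopy limit of this diagram over the nonempty $I$ is the total alternating \v Cech complex. We conclude by (ii).
\end{proof}

\subsection{The comparison theorems}

\begin{thm}\label{thm:main}
In the situation of Construction \ref{constr}, the complex $T^\bullet=C^\bullet(R\Gamma_\et)$, with terms
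\[
T^i=\bigoplus_{m+|I|-1=i}H^m_\et\bigl(U(P_{m,I})_\Kb,\,U(P_{m-1,I})_\Kb;\Z_p\bigr),
\]
has all the properties stated in Theorem \ref{intro:main}. The equivalence $R\Gamma_\et(P)\simeq T^\bullet$ is $G_K$-equivariant, and the equivalence $\RP(P)\simeq\fM(T^\bullet)$ is compatible with Frobenius.
\end{thm}

\begin{proof}
We first check that the functors $R\Gamma_\et$, $\RP$, $\RP/E$, $\Fil_j$ and $\gr_j$ are cellular. For the first we take $\Lambda=\Z_p[G_K]$. Condition (i) holds by Theorems \ref{thm:hodgecell} and \ref{thm:prismcell}.

For $R\Gamma_\et$, condition (ii) is descent for the cover of $U(P)$ by the complements of $A_0,\dots,A_d$. For $\gr_j$, consider the cube of sheaves $I\mapsto\Omega^j_{P_{d,I}}$ on $X$, including the vertex $I=\emptyset$. On $X\setminus A_a$, all the edges of this cube in the direction $a$ are isomorphisms, so the cube is homotopy cartesian there. These open sets cover $X$, and (ii) for $\gr_j$ follows on taking cohomology. By (P1) it then holds for $\Fil_j$ and $\RP/E$, and by completeness for $\RP$.

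Lemma \ref{lem:cellular} now gives $R\Gamma_\et(P)\simeq T^\bullet$. The cells that contribute to $T^i$ have dimension at most $\min(i,d)$, and they are smooth if $P$ is. So the assertions about $T^i$ follow from Proposition \ref{prop:sst}.

The same lemma gives $\RP(P)\simeq\fM^\bullet:=C^\bullet(\RP)$. By naturality, $\fM^\bullet$ is a complex of Breuil--Kisin modules and the equivalence respects Frobenius. The equivalence (P4) is functorial in the pair, so the isomorphisms of Theorem \ref{thm:prismcell}(3) commute with restriction and boundary maps. They therefore form an isomorphism of complexes
\[
T(\fM^\bullet)\cong T^\bullet|_{G_\infty}.
\]
Since the functor $T$ is fully faithful, we get an isomorphism of complexes $\fM^\bullet\cong\fM(T^\bullet)$.

The terms of $\fM^\bullet$ are free, so the crystalline and de Rham formulas follow from (P3). Finally, Theorem \ref{thm:prismcell}(2) identifies $C^\bullet(\Fil_j)$ with the subcomplex $\Fil_j\fM^\bullet$ of $\fM^\bullet/E$. Hence
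\[
R\Gamma(X,\Omega^j_P)[-j]\simeq C^\bullet(\gr_j)=C^\bullet(\Fil_j)/C^\bullet(\Fil_{j-1})=\Hdg^j\fM^\bullet.\qedhere
\]
\end{proof}

\begin{rmk}
The theorem holds for every choice made in Construction \ref{constr}. One cannot, however, replace $T^\bullet$ by an arbitrary quasi-isomorphic complex of lattices, because $\fM$ is not exact.
\end{rmk}

\section{Torsion in \'etale cohomology}

\subsection{Torsion semistability}

\begin{cor}\label{cor:torsion}
Let $P=(X,D)$ be a pair of dimension $d$, and let $U=U(P)$.
\begin{enumerate}
\item For all $n$, the module $H^i_\et(U_\Kb,\Z/p^n)$ is a quotient of two lattices in $T^i[1/p]$. In particular it is torsion semistable with weights in $[0,\min(i,d)]$.
\item For $i\geq1$, the module $H^i_\et(U_\Kb,\Z_p)_\tors$ is torsion semistable with weights in $[0,\min(i-1,d)]$.
\item If $D=\emptyset$ and $d\le i\le 2d$, then $H^i_\et(X_\Kb,\Z/p^n)$ is torsion semistable with weights in $[i-d,d]$.
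\end{enumerate}
If $P$ is smooth, the same holds with ``crystalline'' in place of ``semistable''.
\end{cor}

\begin{proof}
Let $\partial$ be the differential of $T^\bullet$. Since the terms of $T^\bullet$ are torsion-free,
\[
H^i_\et(U_\Kb,\Z/p^n)=\frac{\{t\in T^i:\partial t\in p^nT^{i+1}\}}{\partial T^{i-1}+p^nT^i},
\qquad
H^i_\et(U_\Kb,\Z_p)_\tors=\frac{T^i\cap\partial T^{i-1}[1/p]}{\partial T^{i-1}}.
\]
In the first quotient, both modules lie between $p^nT^i$ and $T^i$. In the second, both are lattices in $\partial T^{i-1}[1/p]$, which is a quotient of $T^{i-1}[1/p]$. This proves (1) and (2).

For (3), write $H^{2d-i}_\et(X_\Kb,\Z/p^n)=L_1/L_2$ as in (1). Poincar\'e duality gives $H^i_\et(X_\Kb,\Z/p^n)\cong (L_2^\vee/L_1^\vee)(-d)$, and $L_2^\vee(-d)$ has weights in $[i-d,d]$.
\end{proof}

\begin{example}
Let $N\geq3$ be prime to $p$. The moduli scheme $\mathcal A_{g,N}$ of principally polarized abelian varieties with level $N$ structure has a smooth projective toroidal compactification over $\Z_p[\zeta_N]$, whose boundary is a relative normal crossing divisor \cite{FC}. So its cohomology modulo $p^n$ in degree $i$ is torsion crystalline with weights in $[0,i]$, for all $p$, $g$, $i$ and $n$.
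\end{example}

\subsection{Pure lattices}
We recall the integral form of the weak Lefschetz theorem. Let $Z$ be a smooth projective $K$-scheme of pure dimension $m+1$, with hyperplane class $h$. Let $Y\subset Z$ be a smooth hypersurface section of degree $e$, and let $\LL$ be a $\Z_p$-local system on $Z$. In this subsection $H^*$ denotes \'etale cohomology over $\Kb$, and we omit pullbacks of $\LL$ from the notation.

Since $Z\setminus Y$ is affine, $H^a(Z\setminus Y,\LL)=0$ for $a>m+1$. The same vanishing with finite coefficients, together with Poincar\'e duality, gives $H^a_c(Z\setminus Y,\LL/p^n)=0$ for $a\le m$. It follows that $H^m_c(Z\setminus Y,\LL)=0$ and that $H^{m+1}_c(Z\setminus Y,\LL)$ is torsion-free. The localization sequences and the projection formula then give the following.
\begin{itemize}
\item[(L1)] The restriction $H^a(Z,\LL/p^n)\to H^a(Y,\LL/p^n)$ is injective for $a\le m$.
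\item[(L2)] The restriction $H^m(Z,\LL)_\tors\to H^m(Y,\LL)_\tors$ is bijective.
\item[(L3)] The Gysin map $\gamma\colon H^a(Y,\LL)\to H^{a+2}(Z,\LL)(1)$ is surjective for $a=m$ and injective for $a=m+1$.
\item[(L4)] For $x\in H^a(Z,\LL)$ we have $\gamma(x|_Y)=e\,h\cup x$.
\end{itemize}
If $e$ is sufficiently divisible, (L4) shows that torsion classes restrict into the kernel of $\gamma$. This is one reason why the hard Lefschetz theorem fails integrally (compare \cite[\S4.3]{De80}). We use it twice.

\begin{thm}\label{thm:pure}
Let $(X,\emptyset)$ be a pair, let $\LL$ be a $\Z_p$-local system on $X_K$, and let $i\geq0$ and $n\geq1$. There are a pair $(Y,\emptyset)$ of dimension $i$, smooth if $X$ is, and a morphism $Y\to X$ such that $M=H^i(X_K,\LL/p^n)$ is a quotient of two lattices in $H^i(Y_K,\LL)[1/p]$.
\end{thm}

\begin{proof}
We may replace $X$ by any pair over it into whose cohomology $M$ injects. Passing to $X\times\PP^{i+1}$, we can assume that $X$ has relative dimension at least $i+1$. Cutting by transverse hypersurfaces and using (L1), we can assume that it has relative dimension exactly $i+1$.

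\emph{Step 1.} By Lemma \ref{lem:bertini} there is a transverse hypersurface section $X'\subset X$ whose degree $e$ is divisible by $p^n$. By (L1), $M$ injects into $H^i(X'_K,\LL/p^n)$. Consider the Bockstein sequence
\[
0\to H^i(X'_K,\LL)/p^n\to H^i(X'_K,\LL/p^n)\xrightarrow{\ \beta\ }H^{i+1}(X'_K,\LL).
\]
For $x\in M$, the class $\beta(x)\in H^{i+1}(X_K,\LL)$ is killed by $p^n$. By (L4),
\[
\gamma\bigl(\beta(x|_{X'})\bigr)=e\,h\cup\beta(x)=0,
\]
so $\beta(x|_{X'})=0$ by (L3). Thus $M$ embeds in $H^i(X'_K,\LL)/p^n$.

\emph{Step 2.} Let $Z=X'\times\PP^1$, with any projective embedding. Choose a transverse hypersurface section $Y\subset Z$ whose degree kills the finite group $H^i(Z_K,\LL)_\tors$. By (L3) and the projective bundle formula we have surjections
\[
H^i(Y_K,\LL)\xrightarrow{\ \gamma\ }H^{i+2}(Z_K,\LL)(1)\longrightarrow H^i(X'_K,\LL).
\]
By (L2) and (L4), the map $\gamma$ kills the torsion of $H^i(Y_K,\LL)$. So the lattice $L=H^i(Y_K,\LL)/\tors$ surjects onto $H^i(X'_K,\LL)/p^n$.

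Let $L_2\subset L$ be the kernel of this surjection, and let $L_1\subset L$ be the preimage of $M$. All the maps are $G_K$-equivariant, we have $p^nL\subset L_2\subset L_1\subset L$, and $M\cong L_1/L_2$. Each operation that we performed preserves smoothness.
\end{proof}

For constant $\LL$ and $i\le d$, this gives a second proof that $H^i(X_K,\Z/p^n)$ is torsion semistable with weights in $[0,i]$, which needs only the comparison theorem of \cite{Ts}. With coefficients, it gives the following.

\begin{cor}
Let $X$ be a smooth projective $\cO_K$-scheme, and let $\LL$ be a crystalline $\Z_p$-local system on $X_K$ with Hodge--Tate weights in $[a,b]$. Then $H^i_\et(X_\Kb,\LL/p^n)$ is torsion crystalline with weights in $[a,b+i]$, for all $i$ and $n$.
\end{cor}

\begin{proof}
We may assume that $X$ is connected. Take a smooth $Y$ as in Theorem \ref{thm:pure}. The pullback of $\LL$ to $Y_K$ is crystalline, so $H^i(Y_K,\LL)[1/p]$ is crystalline by the comparison theorem with coefficients \cite{GR}. By \cite[Theorem 8.4]{Sch}, its weights are jumps of the Hodge filtration on the de Rham cohomology of the associated filtered connection. Since $\dim Y_K=i$, they lie in $[a,b+i]$.
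\end{proof}

\end{document}
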